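\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Blow up on long range manifolds and Kerr space-times]{Blow up for semilinear wave equations on long range asymptotically Euclidean manifolds and Kerr space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the blow up part of the Strauss conjecture, including the critical power and the expected upper bounds of the lifespan, on general long range asymptotically Euclidean manifolds. The metric needs no symmetry and may approach the Euclidean metric at an arbitrarily slow power rate. The result holds for every nontrivial smooth compactly supported profile of small data, with no sign condition, and allows an integrable time-dependent damping. The same method gives blow up for $1<p\le 1+\sqrt2$ on all Kerr space-times with $|a|\le M$.
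\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the nonexistence of global small solutions to semilinear wave equations on curved backgrounds, and the size of their lifespan.

Let $n\ge2$, let $\gm_0$ be the Euclidean metric, and let $\gm$ be a smooth Riemannian metric on $\R^n$. We assume that, outside a compact set, $\gm=\gm_1+\gm_2$ with smooth $\gm_1,\gm_2$ satisfying
\begin{equation}\label{metric}
|\nabla^\beta(\gm_1-\gm_0)|\les\jp{x}^{-\rho-|\beta|}\quad(|\beta|\le2),\qquad
|\gm_2|+|\nabla\gm_2|\les\jp{x}^{-1-\rho}
\end{equation}
for some $\rho>0$. Without loss of generality $\rho\le1/2$. Neither symmetry nor a nontrapping condition is imposed. For $b\in L^1(\R_+)$ we study
\begin{equation}\label{eq}
\begin{cases}
\pa_t^2u+b(t)\pa_tu-\Delta_\gm u=|u|^p,\\
u(0)=\ep u_0,\quad \pa_tu(0)=\ep u_1,
\end{cases}
\end{equation}
where $u_0,u_1$ are real, smooth and supported in a ball $B_{R_0}$. The lifespan of the solution is denoted by $T_\ep$. The Strauss exponent $p_c(n)$ is the positive zero of $\gamma(n,p)=2+(n+1)p-(n-1)p^2$, and we set
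\[
\Lambda_C(\de)=\begin{cases}
C\de^{-2p(p-1)/\gamma(n,p)},&1<p<p_c(n),\\
\exp(C\de^{-p(p-1)}),&p=p_c(n).
\end{cases}
\]

For $\gm=\gm_0$ and $b=0$, small solutions are global if $p>p_c(n)$, see \cite{John,GLS}. They can blow up if $p\le p_c(n)$, see \cite{John,Sid,Sch,YZ,Zhou}, and for data satisfying a sign condition $T_\ep\le\Lambda_C(\ep)$. We refer to \cite{Tak} for the history of the lifespan estimates. In the three dimensional subcritical case, John \cite{John} needed no sign condition for blow up.

On nontrapping manifolds of dimension $3$ or $4$, global existence for $p>p_c(n)$ is known when $\gm_1$ is spherically symmetric and
\begin{equation}\label{short}
|\nabla^\beta\gm_2|\les\jp{x}^{-1-\rho-|\beta|},\qquad|\beta|\le3,
\end{equation}
see \cite{SW,WY,MW}. The blow up theory has required much more. Wakasa and Yordanov \cite{WaYo} treated the critical power for exponentially decaying perturbations of $\gm_0$. Liu and Wang \cite{LW} proved $T_\ep\le\Lambda_C(\ep)$ for $1<p\le p_c(n)$ and $b\in L^1$, assuming that $\gm_1$ is spherically symmetric, that $\gm_2$ decays exponentially, and that $u_0,u_1\ge0$. They conjectured that \eqref{short} is enough \cite[Remark 1.2]{LW}. Later work on exterior domains and on lower order terms \cite{LLWW,Liu} stays within their framework. In \cite{LWK} they obtained blow up on a large class of asymptotically flat backgrounds, for $p<p_c(n)$ and a suitably constructed class of small data.

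Our first theorem proves the conjecture of \cite{LW}. It also removes the symmetry of the long range part and the sign condition on the data.

\begin{thm}\label{thm1}
Let $n\ge2$, $1<p\le p_c(n)$, $b\in L^1(\R_+)$, and assume \eqref{metric}. For every $(u_0,u_1)\ne(0,0)$ in $C_0^\infty(\R^n)^2$ there are $\ep_0,C>0$ such that
\begin{equation}\label{life}
T_\ep\le\Lambda_C(\ep),\qquad0<\ep<\ep_0 .
\end{equation}
If $n=2$ and $\int u_1\,dv_\gm>0$, then also
\begin{equation}\label{life2}
T_\ep\le\begin{cases}C\ep^{-(p-1)/(3-p)},&1<p<2,\\
C\ep^{-1}(\log(1/\ep))^{-1/2},&p=2.\end{cases}
\end{equation}
\end{thm}

\begin{rem}
The theorem contains Theorems 1.1 and 1.2 of \cite{LW}, and its bounds are those of the Euclidean problem. For $b=0$ and nontrapping metrics with spherically symmetric $\gm_1$ and \eqref{short}, Wang \cite{W17} proved lower bounds of the same order as \eqref{life} when $n=3$, $2\le p<p_c(3)$, and when $n=4$, $p=2$. In these cases the order of $T_\ep$, respectively of $\log T_\ep$, is now known for all nontrivial data.
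\end{rem}

The proof uses the test function method of \cite{YZ,Zhou,WaYo}, in the form given by Ikeda, Sobajima and Wakasa \cite{ISW}. Three further ingredients are needed. First, we construct entire solutions of $\Delta_\gm\phi=\la^2\phi$ with prescribed angular profile, using a barrier which is a function of an approximate solution of the eikonal equation. (Radial barriers were used for potentials on flat space in \cite{ITW}.) Second, we show that these solutions detect all nontrivial data, and we correct their sign by adding a positive solution of much lower frequency. Third, in the critical case we use only the scales between $T^{1-\rho/2}$ and $T$. There are still about $\log T$ dyadic scales in this range, and on them the \emph{flat} test functions are accurate up to a negative power of $T$.

Liu and Wang \cite{LW} also expected blow up for $p\le1+\sqrt2$ on black hole backgrounds. On Schwarzschild space-time this is known by \cite{LLM} for $p\le2$ and by Lai and Zhou \cite{LZ} for $2\le p\le1+\sqrt2$. On Kerr space-time, the only blow up result known to us is the subcritical one of \cite{LWK}.

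Let $M>0$, $|a|\le M$ and $r_+=M+\sqrt{M^2-a^2}$. In Boyer--Lindquist coordinates $(t,r,\vartheta,\varphi)$ put
\[
\Sigma=r^2+a^2\cos^2\vartheta,\quad \Delta_r=r^2-2Mr+a^2,\quad A=\frac{(r^2+a^2)^2}{\Delta_r}-a^2\sin^2\vartheta .
\]
With signature $(-,+,+,+)$, consider in the exterior region $r>r_+$
\begin{equation}\label{kerr}
-\Box_{\rm Kerr}u=|u|^p,\qquad(u,\pa_tu)|_{t=0}=\ep(u_0,u_1).
\end{equation}

\begin{thm}\label{thm2}
Let $|a|\le M$, $n=3$ and $1<p\le1+\sqrt2$. Let $u_0,u_1\in C_0^\infty(\{r>r_+\})$, not both zero. For small $\ep$, the energy solution of \eqref{kerr} has finite lifespan, and $T_\ep\le\Lambda_C(\ep^p)$. If $u_0,u_1\ge0$, or if $\int u_1A\,dr\,d\om\neq0$, then $T_\ep\le\Lambda_C(\ep)$.
\end{thm}

For $|a|\ll M$, this complements the global existence theorem of \cite{LMSTW} for $p>1+\sqrt2$.

\begin{rem}
We do not prove the bound $\Lambda_C(\ep)$ for the remaining data in Theorem \ref{thm2}. We also do not prove \eqref{life2} when $\int u_1\,dv_\gm<0$, in which case we obtain only \eqref{life}.
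\end{rem}

\subsubsection*{Outline}
Section \ref{s2} recalls the local theory and treats the damping. Section \ref{s3} constructs the entire solutions and shows that they detect the data. Theorem \ref{thm1} is proved in Section \ref{s4} for $p<p_c(n)$ and in Section \ref{s5} for $p=p_c(n)$. Theorem \ref{thm2} is proved in Section \ref{s6}.

Throughout, $r=|x|$, $\om=x/r$ and $p'=p/(p-1)$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Implicit constants may depend on the equation and on $(u_0,u_1)$, but never on $\ep$.

\section{Local well posedness and the damping term}\label{s2}

Put
\[
m(t)=e^{\int_0^tb},\qquad \cD=m^{-1}\pa_t\,m\,\pa_t=\pa_t^2+b\pa_t,\qquad P=\cD-\Delta_\gm,\qquad d\mu=m\,dt\,dv_\gm .
\]
The following lemma is standard, see \cite[Section 2]{LW}.

\begin{lem}\label{lwp}
Let $1<p\le p_c(n)$ and $q_0=2(n+1)/(n-1)$. For small $\ep$, \eqref{eq} has a unique maximal solution which lies in $C([0,T];\dot H^{1/2})\cap L^{q_0}([0,T]\times\R^n)$ for all $T<T_\ep$. It vanishes where $\operatorname{dist}_\gm(x,B_{R_0})>t$. For each fixed $T_0$ and all sufficiently small $\ep$, we have $T_\ep>T_0$ and $\|u\|_{L^p([0,T_0]\times\R^n)}\les\ep$.
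\end{lem}

\begin{proof}
On $[0,T_0]$ only a compact part of the metric matters, so we may take it to be Euclidean near infinity. Then the local Strichartz estimate
\[
\|u\|_{L^\infty\dot H^{1/2}\cap L^{q_0}_{t,x}}\les_{T_0}\|u(0)\|_{\dot H^{1/2}}+\|u_t(0)\|_{\dot H^{-1/2}}+\|Pu\|_{L^{q_0'}_{t,x}}
\]
holds, see \cite[Proposition 5.4]{SW} and \cite[Corollary 2.2]{LW}. Since $pq_0'\le q_0$ and all iterates have the stated support, Picard iteration converges in a ball of radius $C\ep$.
\end{proof}

By a test function we mean a $C^1$ function $f$, vanishing for $t\ge T$ for some $T<T_\ep$, such that $\cD f$, $\nabla f_t$ and $\nabla^2f$ are continuous. Integration by parts gives
\begin{equation}\label{weak}
\int|u|^pf\,d\mu+\ep D(f)=\int u\,Pf\,d\mu,
\end{equation}
where $D(f)=\int(u_1f-u_0f_t)|_{t=0}\,dv_\gm$.

As in \cite{LW}, we use the modified time $h(t)=\int_0^tm^{-1}\simeq t$, which satisfies $\cD h=0$. For $R\ge1$ let
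\[
\chi_R=\chi(h/R),\qquad Q_R=\{R\le h(t)\le2R\},\qquad T^*=h(T_\ep)\simeq T_\ep .
\]
Then $|\pa_t\chi_R|\les R^{-1}1_{Q_R}$ and $|\cD\chi_R|\les R^{-2}1_{Q_R}$.

\begin{lem}\label{ode}
For each $\la>0$ the equation $\cD y=\la^2y$ has a solution $y_\la$ on $\R_+$ with $y_\la(0)=1$ and
\[
y_\la\simeq e^{-\la t},\qquad-y_\la'\simeq\la y_\la,\qquad|y_\la'+\la y_\la|(t)\les y_\la(t)\|b\|_{L^\infty(t,\infty)} .
\]
The constants depend only on $\|b\|_{L^1}$.
\end{lem}

\begin{proof}
The function $y=\exp(-\la\int_0^te^w)$ is a solution if $w'=2\la\sinh w-b$. Solve this equation backwards from $w(T)=0$. Since $|w|'\ge2\la\sinh|w|-|b|$ almost everywhere,
\[
|w(t)|+2\la\int_t^T\sinh|w|\le\|b\|_{L^1},\qquad|w(t)|\le\int_t^Te^{-2\la(s-t)}|b(s)|\,ds .
\]
Let $T\to\infty$ along a sequence, using the Arzel\`a--Ascoli theorem. The first bound shows that $w$ and $\la\int_0^\infty|e^w-1|$ are bounded, which gives the first two claims. The second bound gives the third.
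\end{proof}

\section{Entire solutions to the equation $\Delta_\gm\phi=\la^2\phi$}\label{s3}

Let $F(s)$ be the mean of $e^{s\om_1}$ over $\Sp^{n-1}$. Then $\Delta F(|x|)=F(|x|)$, all derivatives of $F(|x|)$ are bounded by $F(|x|)$, and
\[
0\le F'\le F,\qquad F(s)\simeq\jp{s}^{-\frac{n-1}2}e^s .
\]
In terms of modified Bessel functions, put
\[
i_\ell(s)=c_ns^{1-\frac n2}I_{\ell+\frac n2-1}(s),\qquad k_\ell(s)=s^{1-\frac n2}K_{\ell+\frac n2-1}(s),
\]
with $c_n$ chosen so that $i_0=F$. We have $i_\ell+|i_\ell'|+|i_\ell''|\les_\ell F$, and $i_\ell(s)\les_\ell sF(s)$ for $\ell\ge1$.

\subsection{An approximate solution of the eikonal equation}
The next lemma is in the spirit of \cite{CS}. We give a direct proof.

\begin{lem}\label{eik}
There is a smooth function $S\ge1$ on $\R^n$ such that
\begin{gather}
S=r+O(r^{1-\rho}),\qquad\nabla S=\om+O(r^{-\rho})\qquad(r\ge1),\label{S1}\\
\big||\nabla S|_\gm^2-1\big|+\Big|\Delta_\gm S-\frac{n-1}S\Big|\les S^{-1-\rho}.\label{S2}
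\end{gather}
\end{lem}

\begin{proof}
For large $R$ let $\tilde\gm=\gm_0+(1-\chi(r/R))(\gm_1-\gm_0)$. Its Christoffel symbols are $O(r^{-1-\rho})$ and its curvature is $O(r^{-2-\rho})$, uniformly in $R$. Both vanish for $r\le R$.

Let $x(s)$ be a unit speed geodesic from the origin. It is straight for $s\le R$. As long as $|x(s)|\ge s/2$ we have $|\ddot x|\les s^{-1-\rho}$, and hence $|\dot x(s)-\dot x(0)|\les R^{-\rho}$. For large $R$, a continuity argument extends this to all $s$. Consequently there is a unit vector $e$ with
\begin{equation}\label{geo}
\dot x(s)=e+O(s^{-\rho}),\qquad x(s)=se+O(s^{1-\rho}).
\end{equation}
In a parallel frame of $\dot x^\perp$, the Jacobi matrix solves
\[
J''=-\mathcal RJ,\qquad J(0)=0,\qquad J'(0)=I,\qquad|\mathcal R(s)|\les s^{-2-\rho}1_{s\ge R}.
\]
Gronwall's inequality, applied to $J(s)=sI-\int_0^s(s-s')\mathcal RJ\,ds'$, gives $|J/s-I|\les R^{-\rho}\le1/2$. Since $(sJ'-J)'=-s\mathcal RJ=O(s^{-\rho})$, we get
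\[
J'J^{-1}=s^{-1}I+O(s^{-1-\rho}).
\]
The origin has no conjugate points, so $\exp_0$ is a covering of $\R^n$ and therefore a diffeomorphism. Thus $S=\operatorname{dist}_{\tilde\gm}(0,\cdot)$ is smooth away from $0$. Its $\tilde\gm$-gradient is $\dot x$, and its Hessian is $J'J^{-1}$ on $\dot x^\perp$ and vanishes in the direction $\dot x$.

Now \eqref{geo} gives \eqref{S1}. For large $r$ we also obtain \eqref{S2} with $\gm_1$ in place of $\gm$, and $\nabla^2S=O(1/r)$. The coefficients of $\gm^{-1}-\gm_1^{-1}$ and of $\Delta_\gm-\Delta_{\gm_1}$ are $O(r^{-1-\rho})$, so \eqref{S2} holds for $\gm$. Finally, modify $S$ on a compact set.
\end{proof}

By \eqref{S2}, for suitable $C$ the function $\int_0^S(1+Cs^{-1-\rho})^{-1}ds=S+O(1)$ is $1$-Lipschitz for $\gm$. Hence there is $R_1$ such that
\begin{equation}\label{supp}
\operatorname{supp}u\subset\{S\le t+R_1\}.
\end{equation}
Also, for a function $B$ of one variable,
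\begin{equation}\label{chain}
\Delta_\gm B(S)=B''+\frac{n-1}SB'+O\big(S^{-1-\rho}(|B'|+|B''|)\big).
\end{equation}

\subsection{Solutions with prescribed profile}

\begin{prop}\label{entire}
There is $\la_0\in(0,1]$ with the following property. For $0<\la\le\la_0$ and each real spherical harmonic $Y$ of degree $\ell$, the equation $\Delta_\gm\phi=\la^2\phi$ has a smooth entire solution $\phi_{\la,Y}$ with
\begin{equation}\label{profile}
|\phi_{\la,Y}-i_\ell(\la S)Y(\om)|\le C_Y\la^\rho F(\la S),\qquad x\ne0 .
\end{equation}
Moreover, $\phi_\la:=\phi_{\la,1}\simeq F(\la S)$ uniformly in $\la$.
\end{prop}

\begin{proof}
We first construct, for small $\la$, a function $V\in W^{2,\infty}_{\rm loc}$ such that
\begin{equation}\label{barrier}
0\le V\les\la^\rho F(\la S),\qquad(\la^2-\Delta_\gm)V\gtrsim\la S^{-1-\rho}F(\la S).
\end{equation}
Let $s_0$ be large. Define $v$ by $v(\infty)=0$, by $v'=0$ on $[0,s_0]$, and by
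\[
-v'(s)=\frac{\la}{s^{n-1}F(\la s)^2}\int_{s_0}^s\sigma^{n-2-\rho}F(\la\sigma)^2\,d\sigma,\qquad s\ge s_0 .
\]
Considering $\la s\le1$ and $\la s\ge1$ separately, we find
\[
0\le-v'\les\frac{\la s^{-\rho}}{1+\la s},\qquad0\le v\les\la^\rho,\qquad|v''|\les\la s^{-1-\rho},
\]
with constants independent of $s_0$ and $\la$. The function $B(s)=F(\la s)v(s)$ satisfies
\begin{gather*}
\la^2B-B''-\tfrac{n-1}sB'=\la s^{-1-\rho}F(\la s)1_{s\ge s_0},\\
|B'|+|B''|\les\la F(\la s)\big(\la^\rho+s^{-\rho}1_{s\ge s_0}\big).
\end{gather*}
By \eqref{chain}, we can fix $s_0$ so that
\[
(\la^2-\Delta_\gm)B(S)\ge\la S^{-1-\rho}F(\la S)\big(\tfrac12\,1_{S\ge s_0}-C\la^\rho\big).
\]
Choose $0\le\zeta\in C_0^\infty$ with $-\Delta_\gm\zeta=1$ on $\{S\le s_0\}$, by cutting off the solution of a Dirichlet problem on a larger ball. Choose $\kappa>0$ with $\kappa|\Delta_\gm\zeta|\le S^{-1-\rho}/4$. Then $V=B(S)+\kappa\la\zeta$ satisfies \eqref{barrier} for small $\la$.

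Next let $Z=i_\ell(\la S)Y(\om)$. If $\ell\ge1$, we multiply $Z$ by a fixed cutoff which vanishes near $0$ and equals $1$ for $r\ge1$. By \eqref{metric} and \eqref{S1}, for $r\ge1$,
\[
\langle\nabla S,\nabla Y\rangle_\gm=O(r^{-1-\rho}),\qquad
\Delta_\gm Y=-\ell(\ell+n-2)S^{-2}Y+O(r^{-2-\rho}).
\]
Together with \eqref{chain}, Bessel's equation and the bounds on $i_\ell$, this shows that $E=(\la^2-\Delta_\gm)Z$ obeys $|E|\les_Y\la S^{-1-\rho}F(\la S)$ on $\R^n$.

Solve $(\la^2-\Delta_\gm)w_j=-E$ in $B_j$ with zero boundary values. The maximum principle gives $|w_j|\le C_YV$. By interior estimates, a subsequence converges to some $w$, and $\phi_{\la,Y}=Z+w$ satisfies \eqref{profile}. The last claim follows by decreasing $\la_0$.
\end{proof}

\subsection{The solutions detect the data}

\begin{prop}\label{detect}
If $(u_0,u_1)\ne(0,0)$, then $D(y_\la\phi_{\la,Y})\ne0$ for some $\la\in(0,\la_0]$ and some spherical harmonic $Y$.
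\end{prop}

We use H\"ormander's unique continuation theorem \cite[Theorem 17.2.6]{Hor} in the following form. Let $a^{jk}$ be real, elliptic and continuous on a ball centered at $0$, with $|\nabla a^{jk}|\les|y|^{\rho-1}$. If $v\in H^2$ satisfies
\[
|a^{jk}\pa_j\pa_kv|\les|y|^{\rho-2}|v|+|y|^{\rho-1}|\nabla v|
\]
and $\int_{|y|<s}v^2=O(s^k)$ for all $k$, then $v=0$.

In particular, solutions of $\Delta_\gm w=cw$ have the usual unique continuation property. Write
\[
\|w\|_R=\Big(R^{-n}\int_{R<|x|<2R}w^2\,dx\Big)^{1/2}.
\]
The theorem also yields the following statement.
\begin{itemize}
\item[(UC)] If $\Delta_\gm w=0$ for $r>R_0$ and $\|w\|_R=O(R^{-k})$ for all $k$, then $w=0$ for $r>R_0$.
\end{itemize}
Indeed, $\gm-\gm_0=O(r^{-\rho})$ and $\nabla\gm=O(r^{-1-\rho})$, so the Kelvin transform $v(y)=|y|^{2-n}w(y/|y|^2)$ satisfies a differential inequality of the above type. By interior estimates, $v$ and its first two derivatives vanish to infinite order at $0$ in the $L^2$ sense.

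\begin{lem}\label{order}
Every nonzero $v\in C_0^\infty(B_{R_0})$ can be written as $v=\Delta_\gm^kf$ with $k\ge0$, $f\in C_0^\infty$, $\operatorname{supp}f\subset\overline{B_{R_0}}$ and $f\notin\Delta_\gm C_0^\infty(\R^n)$.
\end{lem}

\begin{proof}
Otherwise there are $f_k\in C_0^\infty$ with $f_0=v$ and $\Delta_\gm f_{k+1}=f_k$ for all $k$. By unique continuation they are all supported in $\overline{B_{R_0}}$. Expand $v$ in Dirichlet eigenfunctions of $-\Delta_\gm$ on $B_{R_0+1}$. Let $\nu$ be the least eigenvalue for which the projection $e$ of $v$ is nonzero. Then $(-\nu)^kf_k\to e$ in $L^2$. So the eigenfunction $e$ vanishes for $r>R_0$, which contradicts unique continuation.
\end{proof}

Call $w$ a \emph{decaying solution} with parameter $\la>0$ if $\Delta_\gm w=\la^2w$ for $r>R_0$ and $w\to0$ at infinity. The next statement is a three annulus lemma of the kind introduced by Simon \cite{Sim}.

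\begin{lem}\label{three}
Let $\alpha\in\mathbb N+\frac12$.
\begin{enumerate}
\item Let $w_j$ be decaying solutions with parameters $\la_j$. Suppose that $r_j\to\infty$, $\la_jr_j\to\kappa<\infty$ and $\|w_j\|_{r_j}\le2^\alpha\|w_j\|_{2r_j}\ne0$. Then a subsequence of $w_j(r_jy)/\|w_j\|_{2r_j}$ converges in $C^1_{\rm loc}(|y|>1)$ to a solution of $\Delta W=\kappa^2W$ which is bounded near infinity and has $\|W\|_2=1$.
\item There is $\eta>0$ such that, for every decaying solution and $1/\eta\le R\le\eta/\la$,
\[
\|w\|_R\le2^\alpha\|w\|_{2R}\ne0\quad\Longrightarrow\quad\|w\|_{2R}\le2^\alpha\|w\|_{4R}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The rescaled functions are bounded in $L^2(1<|y|<4)$. By interior estimates they are bounded on $|y|=2$, and then on $|y|\ge2$ by the maximum principle. The metrics $\gm(r_jy)$ tend to $\gm_0$ in $C^1_{\rm loc}(y\neq0)$, so interior estimates give the convergence. If $n\ge3$, then $r^{-1/2}$ is $\gm$-superharmonic for large $r$, and comparison gives in addition $W=O(|y|^{-1/2})$.

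(2) If this fails, (1) produces a harmonic function $W$ on $|y|>1$ with
\[
\|W\|_1\le2^\alpha,\qquad\|W\|_2=1,\qquad\|W\|_4\le2^{-\alpha}.
\]
It is bounded near infinity, and decays there if $n\ge3$. Thus $W=\sum_\ell|y|^{2-n-\ell}Y_\ell(\om)$, and $\|W\|_s^2=\sum_kc_ks^{-2k}$, where the sum is over integers and $c_k\ge0$. Since $\alpha$ is not an integer,
\[
2\ge4^{-\alpha}\|W\|_1^2+4^\alpha\|W\|_4^2=\sum_kc_k4^{-k}\big(4^{k-\alpha}+4^{\alpha-k}\big)>2\|W\|_2^2=2,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detect}]
By Lemma \ref{order}, write $u_0=\Delta_\gm^jf_0$ and $u_1=\Delta_\gm^kf_1$, omitting a datum if it vanishes. With $\nu_\la=-y_\la'(0)\simeq\la$,
\[
D(y_\la\phi_{\la,Y})=\int(\la^{2k}f_1+\nu_\la\la^{2j}f_0)\phi_{\la,Y}\,dv_\gm .
\]
As $2k\ne2j+1$, one of the two coefficients dominates when $\la\to0$, and we divide by it. It remains to prove that $\int f_\la\phi_{\la,Y}\,dv_\gm\ne0$ for some small $\la$ and some $Y$, where the $f_\la$ are supported in $\overline{B_{R_0}}$ and converge in $C_0^\infty$ to some $f\notin\Delta_\gm C_0^\infty$.

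Let $w_\la=(\la^2-\Delta_\gm)^{-1}f_\la\in H^1$. By interior estimates this is a decaying solution. Its maximum modulus $M_\la$ is attained in $\overline{B_{R_0}}$. Testing the equation against $f$ gives $M_\la\gtrsim1$. Along a sequence $\la\to0$, we therefore have $w_\la/M_\la\to w_0$ locally uniformly, with
\[
-\Delta_\gm w_0=cf,\qquad0\le c<\infty,\qquad\max|w_0|=1 .
\]
The function $w_0$ is not compactly supported. This follows from the choice of $f$ if $c>0$, and from the maximum principle if $c=0$.

By (UC), there is $\alpha\in\mathbb N+\frac12$ such that $\|w_0\|_R<2^\alpha\|w_0\|_{2R}$ for arbitrarily large $R$. Fix such an $R\ge\max(R_0,1/\eta)$, with $\eta$ as in Lemma \ref{three}. The same inequality holds for $w_\la$ when $\la$ is small. Iterating Lemma \ref{three}(2), we find $r_\la$ with
\[
\eta<\la r_\la\le2\eta,\qquad\|w_\la\|_{r_\la}\le2^\alpha\|w_\la\|_{2r_\la}\ne0 .
\]
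Pass to a subsequence with $\la r_\la\to\kappa>0$ and apply Lemma \ref{three}(1). The limit $W$ is nonzero and bounded near infinity, so $W=\sum_\ell k_\ell(\kappa|y|)Y_\ell(\om)$. Choose $\ell$ with $Y:=Y_\ell\ne0$.

By \eqref{profile}, \eqref{S1} and interior estimates, $\phi_{\la,Y}(r_\la y)\to i_\ell(\kappa|y|)Y(\om)$ in $C^1_{\rm loc}(y\ne0)$. Green's formula gives
\[
\int f_\la\phi_{\la,Y}\,dv_\gm=\int_{|x|=2r_\la}(w_\la\pa_{\bf n}\phi_{\la,Y}-\phi_{\la,Y}\pa_{\bf n}w_\la)\,d\sigma_\gm .
\]
After division by $r_\la^{n-2}\|w_\la\|_{2r_\la}$, the right side tends to
\[
2^{n-1}\kappa\,(k_\ell i_\ell'-i_\ell k_\ell')(2\kappa)\int_{\Sp^{n-1}}Y^2\,d\om\ne0 .\qedhere
\]
\end{proof}

\section{Blow up in the subcritical case}\label{s4}

We list the facts on which the proof of \eqref{life} rests, so that it can be reused in Section \ref{s6}. Put $P_0=\cD-\Delta$ and
\begin{gather*}
|\pa f|=|f_t|+|\nabla f|,\qquad|\pa^2f|=|\cD f|+|\nabla f_t|+|\nabla^2f|,\\
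\Psi_\la=e^{-\la(t-S)}\jp{\la x}^{-\frac{n-1}2}.
\end{gather*}
Call $\psi$ \emph{$\la$-admissible} if $|\psi|\les\Psi_\la$ and if, for $1\le R<T^*/2$, identity \eqref{weak} holds with $f=\chi_R\psi$ and
\[
|P(\chi_R\psi)|\les R^{-1}\Psi_\la1_{Q_R}.
\]
\begin{itemize}
\item[(P1)] We have $d\mu\simeq dt\,dx$, the function $S$ is bounded on bounded sets and satisfies \eqref{S1} for large $r$, and \eqref{supp} holds. Also $u\in L^p(\{t\le T\})$ for $T<T_\ep$, and $\int_{t\le T_0}|u|^p\,d\mu\les\ep^p$ for fixed $T_0$ and small $\ep$.
\item[(P2)] Identity \eqref{weak} holds for test functions which are radial in $x$. For these, $|D(f)|\les\sup_{r\le R_0}(|f|+|f_t|)|_{t=0}$ and
\[
|Pf-P_0f|\les\jp x^{-\rho}|\pa^2f|+\jp x^{-1-\rho}|\pa f| .
\]
\item[(P3)] For $0<\la\le\la_0$ there is a $\la$-admissible $\psi_\la$ with $\psi_\la\simeq\Psi_\la$ and $|D(\psi_\la)|\les1$, uniformly in $\la$.
\end{itemize}
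For \eqref{eq}, (P1) and (P2) are clear. Each $\psi=y_\la\phi_{\la,Y}$ solves $P\psi=0$ and is $\la$-admissible, since
\begin{equation}\label{comm}
|P(\chi_R\psi)|=|(y_\la\cD\chi_R+2y_\la'\pa_t\chi_R)\phi_{\la,Y}|\les_Y(R^{-2}+\la R^{-1})\Psi_\la1_{Q_R}.
\end{equation}
So (P3) holds with $\psi_\la=y_\la\phi_\la$.

In view of Proposition \ref{detect}, the bound \eqref{life} follows from the next two results.

\begin{lem}\label{sign}
Assume {\rm(P1)}, {\rm(P3)}, and that $D(\psi)\ne0$ for some $\la_1$-admissible $\psi$ with $0<\la_1\le\la_0$. Then there is $\la>0$ such that, for small $\ep$ and with $\de=\ep$,
\begin{equation}\label{front}
\de\les R^{-1}\int_{Q_R}|u|\Psi_\la\,d\mu,\qquad1\le R<T^*/2 .
\end{equation}
\end{lem}

\begin{prop}\label{crit}
Assume {\rm(P1)}, {\rm(P2)} and $1<p\le p_c(n)$. Suppose that \eqref{front} holds for a fixed $\la>0$ and all $R<T^*/2$ larger than a fixed constant. If $\de$ and $\ep$ are small, then $T_\ep\le\Lambda_C(\de)$.
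\end{prop}

\subsection{Removing the sign condition}

\begin{proof}[Proof of Lemma \ref{sign}]
Normalize $\psi$ so that $D(\psi)=2$. Fix $\kappa>0$ with $\kappa|D(\psi_\la)|\le1$ for all $\la$. Let $\la\le\la_1/2$. On the set $\{S\le t+R_1\}$,
\[
\frac{\Psi_{\la_1}}{\Psi_\la}=e^{-(\la_1-\la)(t-S)}\Big(\frac{\jp{\la x}}{\jp{\la_1x}}\Big)^{\frac{n-1}2}
\les e^{-\la_1t/4}+\big(\la+\jp t^{-1}\big)^{\frac{n-1}2},
\]
as one sees by considering $S\le t/2$ and $S\ge t/2$. The constant does not depend on $\la$. Hence we can fix a small $\la$ and a large $T_0$ such that
\[
\Theta=\psi+\kappa\psi_\la\ge0\qquad\text{when }S\le t+R_1,\ t\ge T_0 .
\]
Also $D(\Theta)\ge1$, and $\Psi_{\la_1}\les\Psi_\la$ on the support of $u$. By (P1), $\int|u|^p\chi_R\Theta\,d\mu\ge-C\ep^p$. Thus \eqref{weak} with $f=\chi_R\Theta$ gives
\[
\ep-C\ep^p\les R^{-1}\int_{Q_R}|u|\Psi_\la\,d\mu .\qedhere
\]
\end{proof}

\subsection{Upper and lower bounds}
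Let $Q_R^\sharp=Q_R\cap\{r\ge t/2\}$.

\begin{lem}\label{bounds}
Under the assumptions of Proposition \ref{crit}, for $1\le R<T^*/4$,
\begin{align}
\int_{Q_R^\sharp}|u|^p\,d\mu&\les R^{n+1-2p'},\label{up1}\\
\int_{h\le2R}|u|^p\,d\mu&\les1+R^{1-p'}\int_{|x|\le R}\jp x^{-p'}dx .\label{up2}
\end{align}
If also $R\ge C\log(1/\de)$ with $C$ large, then
\begin{equation}\label{low}
\int_{Q_R^\sharp}|u|^p\,d\mu\gtrsim\de^pR^{n-(n-1)p/2}.
\end{equation}
\end{lem}

\begin{proof}
Take $f=\zeta^k$ in \eqref{weak}, where $0\le\zeta\le1$ and $k\ge2p'$ is an integer, so that $\zeta^{k-2}\le f^{1/p}$.

For \eqref{up1}, let $\zeta=\zeta_1(h/R)\zeta_2(r/R)$ equal $1$ on $Q_R^\sharp$, where $\zeta_1$ is supported in $(1/2,4)$ and $\zeta_2$ vanishes near $0$. Then $D(f)=0$, and $|Pf|\les R^{-2}f^{1/p}$ by (P2). The part of the support of $u$ where $h\le4R$ has measure $O(R^{n+1})$, so H\"older's inequality gives \eqref{up1}.

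For \eqref{up2}, let $\zeta=\chi_{2R}$. Then $|D(f)|\les1$. On the support of $u$, (P2) gives $|Pf|\les R^{-1}\jp x^{-1}f^{1/p}$. Now apply Young's inequality.

By \eqref{up2} and H\"older's inequality, $\int_{Q_R}|u|\,d\mu\les R^{n+1}$. On $Q_R\setminus Q_R^\sharp$ we have $\Psi_\la\les e^{-cR}$. For $R\ge C\log(1/\de)$ we may therefore replace $Q_R$ by $Q_R^\sharp$ in \eqref{front}. Since $\pa_rS\ge1/2$ for large $r$, the shell $\{s\le S\le s+1\}$ has volume $O(\jp s^{n-1})$. Hence
\[
\int_{Q_R^\sharp\cap\{S\le t+R_1\}}\Psi_\la^{p'}\,d\mu\les R^{n-(n-1)p'/2}.
\]
H\"older's inequality in \eqref{front} gives \eqref{low}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit} for $p<p_c(n)$]
We have
\[
\Big(n-\frac{(n-1)p}2\Big)-(n+1-2p')=\frac{\gamma(n,p)}{2(p-1)}>0 .
\]
By \eqref{up1} and \eqref{low}, every $R$ with $C\log(1/\de)\le R<T^*/4$ satisfies $R\les\de^{-2p(p-1)/\gamma(n,p)}$. This is the claimed bound.
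\end{proof}

\subsection{Proof of \eqref{life2}}
Let $n=2$ and $\int u_1\,dv_\gm>0$. For $f=\chi_R^k$ as above, $|Pf|=|\cD f|\les R^{-2}f^{1/p}$. By \eqref{weak} and Young's inequality,
\begin{equation}\label{two}
\ep+\int_{h\le R}|u|^p\,d\mu\les R^{3-2p'},\qquad1\le R<T^*/2 .
\end{equation}
Since $2p'-3=(3-p)/(p-1)$, this proves the case $p<2$.

Let $p=2$. By \eqref{profile}, $D(\psi_\la)\to\int u_1\,dv_\gm$ as $\la\to0$. Fix a small $\la_1$, and for large $R$ let $\Theta$ be the sum of $\psi_\la$ over dyadic $\la\in[1/R,\la_1]$. Then $\Theta\ge0$ and $D(\Theta)\gtrsim\log R$. By \eqref{comm}, on the support of $u$,
\[
|P(\chi_R\Theta)|\les R^{-1}1_{Q_R}\sum_\la\la\Psi_\la\les R^{-3/2}\jp{t-S}^{-1/2}1_{Q_R}.
\]
The $L^2$ norm of the right side over that support is $O(R^{-1/2}(\log R)^{1/2})$. For $R<T^*/4$, \eqref{two} gives $\|u\|_{L^2(Q_R)}\les R^{-1/2}$. So \eqref{weak} yields $\ep\log R\les R^{-1}(\log R)^{1/2}$, which completes the proof of \eqref{life2}.

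\section{Blow up in the critical case}\label{s5}

We now prove Proposition \ref{crit} for $p=p_c(n)$. Put
\[
q=\frac{n-1}2-\frac1p=n+1-2p'=n-\frac{(n-1)p}2>0 .
\]
Since $p>(n+1)/(n-1)$, we have $p'<n$. After decreasing $\rho$, we may assume that $(1+\rho)p'<n$. Lemma \ref{bounds} now gives
\begin{equation}\label{twosided}
\int_{h\le2R}|u|^p\,d\mu\les R^q,\qquad\int_{Q_R}|u|^p\,d\mu\gtrsim\de^pR^q,
\end{equation}
for $1\le R<T^*/4$, the second inequality requiring $R\ge C\log(1/\de)$.

Let $N\ge\de^{-p(p-1)}$ be an integer with $2^N<T^*/4$. It suffices to show that $N\les\de^{-p(p-1)}$. Set
\[
N_0=\lceil(1-\rho/2)N\rceil,\qquad L=2^{N_0},\qquad\theta=L+t,\qquad\sigma=L+|t-r| .
\]
Since $N$ is large, (P1) shows that the part of the support of $u$ where $h\le2^N$ lies in
\[
\Omega=\{h(t)\le2^N,\ r\le t+L\}.
\]
All estimates below are on $\Omega$, where $L\le\sigma\les\theta\les2^N$. Their constants are independent of $N$.

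\subsection{Test functions}
We use a superposition of flat solutions, as in \cite{WaYo}, truncated at frequency $1/L$:
\[
\Phi(t,x)=\sum_{\la}\la^qy_\la(t)F(\la r),\qquad\la=2^{-j},\ j\ge N_0 .
\]
This function is radial and $P_0\Phi=0$. Let $G=\theta^{-\frac{n+1}2}\sigma^{-1/p'}$, and note that $G\gtrsim\theta^{-q-2}$.

\begin{lem}\label{Phi}
We have $\Phi\simeq\theta^{-q}$, $|\pa\Phi|\les\theta G$ and $|\pa^2\Phi|\les\theta G/\sigma$.
\end{lem}

\begin{proof}
The term with $\la\simeq1/\theta$ gives $\Phi\gtrsim\theta^{-q}$. On $\Omega$ we have $t-r\ge\sigma-3L$ and $\theta\le r+\sigma$. Hence $\jp{\la\theta}\les\jp{\la r}\jp{\la\sigma}$, and for $\la\le1/L$,
\[
y_\la(t)F(\la r)\les\jp{\la r}^{-\frac{n-1}2}e^{-\la\sigma}\les\jp{\la\theta}^{-\frac{n-1}2}e^{-\la\sigma/2}.
\]
Since $0<q<(n-1)/2$, summation gives $\Phi\les\theta^{-q}$. By Lemma \ref{ode}, each derivative costs a factor $\la$. So for $k=1,2$,
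\[
|\pa^k\Phi|\les\theta^{-\frac{n-1}2}\sum_\la\la^{k-1/p}e^{-\la\sigma/2}\les\theta^{-\frac{n-1}2}\sigma^{1/p-k}.\qedhere
\]
\end{proof}

Let $L\le R\le2^{N-1}$ and $f=\chi_R\Phi$. On $Q_R$ we have $\theta\simeq R$. Therefore $f$ obeys the same derivative bounds as $\Phi$, and $|P_0f|\les G1_{Q_R}$. By (P2),
\begin{equation}\label{Pf}
|D(f)|\les L^{-q},\qquad|Pf|\les G1_{Q_R}+E,
\end{equation}
where $E=\big(\jp x^{-\rho}\sigma^{-1}+\jp x^{-1-\rho}\big)\theta G$.

\begin{lem}\label{err}
We have
\[
\int_{Q_R\cap\Omega}G^{p'}\Phi^{1-p'}d\mu\les N,\qquad\int_\Omega E^{p'}\Phi^{1-p'}d\mu\les2^{-\rho p'N/2}N^2 .
\]
\end{lem}

\begin{proof}
The identities for $q$ give $G^{p'}\Phi^{1-p'}\simeq\theta^{-n}\sigma^{-1}$. The integral of this function over $r\le t+L$ is $O(N/\theta)$, which proves the first bound.

Where $r\ge\theta/4$, we have $E\les\theta^{1-\rho}L^{-1}G\les2^{-\rho N/2}G$. Where $r\le\theta/4$, we have $\sigma\simeq\theta$ and $E\les\jp x^{-1-\rho}\theta^{-q-1}$. Since $(1+\rho)p'<n$ and $\theta\ge2^{N/2}$,
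\[
\int_{r\le\theta/4}E^{p'}\Phi^{1-p'}dx\les\theta^{-q-p'+n-(1+\rho)p'}=\theta^{-1-\rho p'}\le2^{-\rho p'N/2}\theta^{-1}.
\]
Integration in $t$ gives the second bound.
\end{proof}

\subsection{Proof of blow up}
The last step is a discrete form of the argument in \cite{ISW}. For $N_0\le k\le N$ let
\[
J_k=\int_{h\le2^k}|u|^p\Phi\,d\mu .
\]
By \eqref{twosided} and Lemma \ref{Phi},
\begin{equation}\label{J}
J_{N_0}\les1,\qquad\de^p\les J_{k+1}-J_k\les1\quad(N_0\le k<N).
\end{equation}
In particular $J_N\les N$. Use \eqref{weak} with $f=\chi_{2^k}\Phi$. By \eqref{Pf}, H\"older's inequality and Lemma \ref{err},
\begin{equation}\label{rec}
J_k\les N^{1/p'}(J_{k+1}-J_k)^{1/p}+2^{-\rho N/2}N^{2/p'+1/p}+L^{-q}.
\end{equation}

Let $N_1=\lceil(N_0+N)/2\rceil$. For $k\ge N_1$, \eqref{J} gives $J_k\gtrsim\de^pN\ge N^{1-1/(p-1)}$. The last two terms in \eqref{rec} are exponentially small in $N$, so they can be absorbed. Thus $Z_k=J_k/N$ satisfies
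\[
\de^p\les Z_k\les1,\qquad Z_{k+1}\ge Z_k+cZ_k^p\qquad(N_1\le k<N).
\]
Because $Z_k$ is bounded,
\[
Z_k^{1-p}-Z_{k+1}^{1-p}\ge Z_k^{1-p}\big(1-(1+cZ_k^{p-1})^{1-p}\big)\gtrsim1 .
\]
Summing over $k$, we conclude that
\[
N\les N-N_1\les Z_{N_1}^{1-p}\les\de^{-p(p-1)}.
\]
This completes the proof of Proposition \ref{crit} and of Theorem \ref{thm1}.

\section{Blow up on Kerr space-times}\label{s6}

Let $P=-\Box_{\rm Kerr}$, $d\mu=\Sigma\,dt\,dr\,d\om$ and $x=r\om$. We verify (P1)--(P3) on $\{|x|>r_+\}$, with $n=3$, $b=0$ and $\rho=1/2$, after a change of the time variable.

The coefficients of $P$ do not depend on $\varphi$. For functions $f$ independent of $\varphi$,
\[
\Sigma Pf=Af_{tt}-\pa_r(\Delta_rf_r)-\Delta_{\Sp^2}f ,
\]
and \eqref{weak} holds with $D(f)=\int(u_1f-u_0f_t)|_{t=0}\,A\,dr\,d\om$.

\subsection{Change of variable}
Fix a large $r_1$ beyond the support of the data. For $\nu\in[0,a^2]$ let
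\[
W_\nu=\big((r^2+a^2)^2-\nu\Delta_r\big)^{1/2}\simeq r^2,\qquad s_\nu=\int_{r_1}^r\frac{W_\nu}{\Delta_r}\,dr,\qquad r^*=s_0 .
\]
The function $W_\nu$ is increasing. Since $(W_0-W_\nu)/\Delta_r=O(r^{-2})$, we have $s_\nu=r^*+O(1)$, uniformly in $r$ and $\nu$.

The differentials of $t\pm s_{a^2}$ have squared length $-a^2\cos^2\vartheta/\Sigma\le0$. Hence solutions are supported in $|r^*|\le t+R_1$, which is a compact subset of the exterior region for bounded $t$. As $H^1_{\rm loc}\subset L^{2p}_{\rm loc}$, the energy inequality gives a unique maximal energy solution. On every fixed time interval, for small $\ep$, it satisfies
\begin{equation}\label{lin}
u=\ep u_{\rm lin}+O(\ep^p)\quad\text{in }L^p,
\end{equation}
where $u_{\rm lin}$ is the linear solution with data $(u_0,u_1)$.

Choose $r_2>r_+$ such that the data vanish near $\{r\le r_2\}$. Let $\zeta(r)\in[0,1]$ be smooth, equal to $1$ near $r_+$ and to $0$ for $r\ge r_2$. Put
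\[
\beta(r)=\int_r^{\infty}\zeta\,\frac{r^2+a^2}{\Delta_r}\,dr\ge0,\qquad\tau=t+\beta,\qquad S=r^*+\beta .
\]
Then $S$ is constant near $r_+$, $S=r+O(\log r)$ at infinity, and $\tau-S=t-r^*$. Moreover $\tau\ge t$, with equality near the support of the data. We extend $u$ by zero to $t<0$ and use $\tau$ as the time variable in Sections \ref{s4} and \ref{s5}. In particular $\chi_R=\chi(\tau/R)$. Property (P1) follows from the above.

For $f=f(\tau,r)$,
\[
\Sigma Pf=(A-\Delta_r\beta'^2)f_{\tau\tau}-2\Delta_r\beta'f_{\tau r}-(\Delta_r\beta')'f_\tau-\pa_r(\Delta_rf_r).
\]
All coefficients are bounded on $(r_+,r_2]$. For $r\ge r_2$ we have $\beta=0$ and
\[
A/\Sigma=1+O(r^{-1}),\qquad\Delta_r/\Sigma=1+O(r^{-1}),\qquad\Delta_r'/\Sigma=2/r+O(r^{-2}).
\]
This proves (P2).

\subsection{Positive solutions}
Let $0<\la\le1$. The lowest eigenvalue of $-\Delta_{\Sp^2}-\la^2a^2\sin^2\vartheta$ has the form $-\la^2\nu$ with $\nu\in[0,a^2]$. Its eigenfunction $e_\la$, normalized to have mean $1$, is positive and independent of $\varphi$. By Harnack's inequality and elliptic estimates, $e_\la\simeq1$ uniformly in $\la$, and $e_\la\to1$ uniformly as $\la\to0$.

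Write $W=W_\nu$ and $s=s_\nu$. The function $\psi_\la=e^{-\la t}H(s)e_\la(\vartheta)$ solves $P\psi_\la=0$ provided that
\[
(WH_s)_s=\la^2WH .
\]
On $s\le0$ we apply Lemma \ref{ode} in the variable $-s$, with $b=-W_s/W$. This coefficient has uniformly bounded integral, and it is $O(\Delta_r)$. Since $\Delta_r$ is increasing, we obtain a solution with $H(0)=1$ and
\begin{equation}\label{H}
H\simeq e^{\la s},\qquad H_s\simeq\la H,\qquad|H_s-\la H|\les\Delta_rH\qquad(s\le0).
\end{equation}

On $s\ge0$, the function $v=W^{1/2}H$ solves $v_{ss}=(\la^2+U)v$, where
\[
U=W^{-1/2}(W^{1/2})_{ss}=2Mr^{-3}+O(r^{-4}).
\]
If $r_1$ is large, then $0\le U\les\jp s^{-3}$, $v(0)\simeq1$ and $v_s(0)\simeq1$. We have
\[
v(s)=v(0)\cosh\la s+v_s(0)\frac{\sinh\la s}\la+\int_0^s\frac{\sinh\la(s-s')}\la\,Uv\,ds' .
\]
The first two terms together are comparable to $v_0(s)=e^{\la s}(1+s)/(1+\la s)$. The kernel is nonnegative and $O(e^{-\la s'}v_0(s))$. Since $(1+s)U$ is integrable, Gronwall's inequality gives $v\simeq v_0$. Combining this with \eqref{H}, we get $\psi_\la\simeq\Psi_\la$ uniformly in $\la$.

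Next, with $\pa_r\psi_\la$ taken at fixed $t$,
\[
P(\chi_R\psi_\la)=\psi_\la P\chi_R+\frac{2\chi'(\tau/R)}{R\Sigma}\big(A\,\pa_t\psi_\la-\Delta_r\beta'\,\pa_r\psi_\la\big).
\]
By the formula for $\Sigma Pf$ above, $|P\chi_R|\les R^{-1}1_{Q_R}$. Near $r_+$, the last bracket equals
\[
\psi_\la\Big(-\la A+\frac{(r^2+a^2)W}{\Delta_r}\,\frac{H_s}H\Big).
\]
This is $O(\psi_\la)$, by \eqref{H} and because $(r^2+a^2)W/\Delta_r=A+O(1)$. Away from $r_+$, the bracket is clearly $O(\Sigma\psi_\la)$. Hence $\psi_\la$ is $\la$-admissible. Finally,
\[
D(\psi_\la)=\int(u_1+\la u_0)He_\la A\,dr\,d\om
\]
is bounded in $\la$. This proves (P3).

\subsection{Proof of Theorem \ref{thm2}}
Suppose that $D(\psi_\la)\ne0$ for some $\la\in(0,1]$. Then Lemma \ref{sign} and Proposition \ref{crit} give $T_\ep\le\Lambda_C(\ep)$. This case occurs if $u_0,u_1\ge0$. It also occurs if $\int u_1A\,dr\,d\om\ne0$, since by \eqref{H} this integral is the limit of $D(\psi_\la)$ as $\la\to0$.

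Otherwise $D(\psi_1)=0$. For $R$ larger than a fixed constant, $\chi_R=1$ on the part of the support of $u$ where $t\le1$. Since $u_{\rm lin}$ does not vanish identically there, \eqref{weak} and \eqref{lin} give
\[
\ep^p\les\int|u|^p\chi_R\psi_1\,d\mu\les R^{-1}\int_{Q_R}|u|\Psi_1\,d\mu .
\]
This is \eqref{front} with $\de=\ep^p$, and Proposition \ref{crit} yields $T_\ep\le\Lambda_C(\ep^p)$. \qed

\end{document}
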